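# Balanced metrics of constant Chern scalar curvature on blow-ups, without gluing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fusi and Giusti used a gluing construction to obtain balanced metrics of constant negative Chern scalar curvature on blow-ups of Chern–Ricci flat balanced orbifolds. We give a short proof of their theorem that uses only standard second-order elliptic theory. It shows more: in dimension $n\ge3$, every balanced class of non-positive degree contains a metric of constant Chern scalar curvature. The same argument prescribes the volume form, up to a constant factor, in any balanced class.

## 1. Introduction

Throughout, $M$ and $X$ are compact connected complex manifolds, or orbifolds with isolated singularities, of dimension $n\ge 3$. On an orbifold, smoothness and local estimates refer to uniformising charts.

A Hermitian metric $\omega$ on $X$ is *balanced* if $d\omega^{n-1}=0$. Its *balanced class* is $[\omega^{n-1}]\in H^{n-1,n-1}_{BC}(X,\mathbb R)$. For a volume form $\mu$, the form $\operatorname{Ric}(\mu)=-i\partial\bar\partial\log\mu$ represents $2\pi c_1^{BC}(X)$. The Chern–Ricci form of $\omega$ is $\operatorname{Ric}(\omega^n)$, and its Chern scalar curvature is
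$$s(\omega)=n\,\frac{\operatorname{Ric}(\omega^n)\wedge\omega^{n-1}}{\omega^n}.$$

**Theorem 1.** *Let $\tilde\omega$ be a balanced metric on $M$ that is Chern–Ricci flat or, more generally, satisfies $c_1^{BC}(M)\cdot[\tilde\omega^{n-1}]\le0$. Let $\pi:X\to M$ be the blow-up at distinct smooth points $p_1,\dots,p_k$, with exceptional divisors $E_1,\dots,E_k$, and let $a_1,\dots,a_k>0$. There is $\varepsilon_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0)$, $X$ has a balanced metric $\omega_\varepsilon$ of constant negative Chern scalar curvature with*
$$[\omega_\varepsilon^{n-1}]=\pi^*[\tilde\omega^{n-1}]+\varepsilon^{2n-2}\Big(-\sum_j a_j[E_j]\Big)^{n-1}.\tag{1}$$

The Chern–Ricci flat case is the main theorem of Fusi and Giusti [FG, Theorem 1]. That paper also assumes that the points are smooth and that $n\ge3$. For $n=2$, balanced means Kähler, which is the setting of Arezzo and Pacard [AP].

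In the statement in [FG], the minus sign in (1) is printed outside the power. For even $n$ this makes no difference. For odd $n$ it is a misprint: the printed class has negative integral over $E_j$, and the sign in (1) is the one computed in [FG, §1.2].

### Previous work

To my knowledge, the only earlier proof is the gluing argument of [FG], which follows [AP] and [GS]. It flattens $\tilde\omega$ near the points and inserts Burns–Simanca metrics. It then inverts a fourth-order operator in weighted Hölder spaces, uniformly in $\varepsilon$. This requires a study of three limiting geometries and of the kernel of $\Delta_\omega+\frac1{n-1}|\partial\omega|^2$.

Angella, Calamai and Spotti [ACS] found metrics of constant Chern scalar curvature in every conformal class of non-positive degree. However, a non-constant conformal change destroys the balanced condition.

Fu, Wang and Wu [FWW] posed the related problem of prescribing the volume form in a balanced class; see also [To, §4]. It was solved on manifolds that also carry a Kähler metric [TW] or an astheno-Kähler metric [STW], and under sign conditions on an auxiliary metric [Ge, Hu].

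### What is new

We deduce Theorem 1 from the following result, which I have not found in the literature.

**Theorem 2.** *Let $\mathfrak b$ be a balanced class on $X$.*

*(a) If $c_1^{BC}(X)\cdot\mathfrak b\le0$, there is a smooth metric $\omega$ with $\omega^{n-1}\in\mathfrak b$ and $s(\omega)$ constant. The constant has the sign of $c_1^{BC}(X)\cdot\mathfrak b$.*

*(b) For every smooth volume form $\nu$, there are a constant $\lambda>0$ and a smooth metric $\omega$ with $\omega^{n-1}\in\mathfrak b$ and $\omega^n=\lambda\nu$.*

Part (b) is not needed for Theorem 1, but it requires no extra work. It solves the existence problem of [FWW] without any auxiliary metric.

The proof uses no model metric on the blow-up, no weighted spaces, no fourth-order operator and no estimate uniform in $\varepsilon$. Unlike gluing, it does not describe the shape of $\omega_\varepsilon$ as $\varepsilon\to0$. Such a description is not part of [FG, Theorem 1].

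### The idea and its sources

For $n\ge3$, the flat metric has a compactly supported balanced deformation that preserves the volume form to first order and lowers it to second order. We place copies of this "bump" along a very fine net in $X$, with adjustable amplitudes. To leading order, changing the volume form then amounts to solving an equation $qv-t^{-2}\Delta v=h$ with $q\ge0$, to which the maximum principle applies. Every metric looks flat at a small enough scale, so the size of the change we can achieve does not depend on the metric. Finitely many steps therefore suffice.

Planting many small copies of one Euclidean deformation is an idea of Lohkamp [Lo]. Using the quadratic effect of a fine perturbation goes back to Nash [Na]. That balanced deformations can lower the volume of a flat torus was observed in [FWW]. Lemma 3 combines the sub- and supersolution argument of Kazdan and Warner [KW] with a principle familiar from homogenisation: divergence-free coefficients act through their averages.

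## 2. Theorem 2 implies Theorem 1

Take coordinates $z$ centred at $p_j$, and a cut-off function $\chi_j$ equal to $1$ near $p_j$. Choose the supports of the $\chi_j$ disjoint. The form
$$\gamma_j=\frac{i}{2\pi}\partial\bar\partial\Big(\chi_j\cdot\big(\log|z|^2+|z|^2\big)\Big)$$
on $X\setminus E_j$ extends smoothly across $E_j$ and is positive near $E_j$. Indeed, near $E_j$ the blow-up is a submanifold of $\mathbb C^n\times\mathbb P^{n-1}$, and $\gamma_j$ is the restriction of a product Kähler form. By the Poincaré–Lelong formula, $[\gamma_j]=-[E_j]$. Hence
$$\Omega_\varepsilon=\pi^*\tilde\omega^{n-1}+\varepsilon^{2n-2}\Big(\sum_j a_j\gamma_j\Big)^{n-1}$$
is a closed form in the class (1).

On a fixed neighbourhood of $\bigcup E_j$, the first term is semipositive and the second is positive. On the compact complement, the first term is positive. So $\Omega_\varepsilon>0$ for all small $\varepsilon$. Every positive $(n-1,n-1)$-form is the $(n-1)$-th power of a unique Hermitian metric [Mi], so (1) is a balanced class.

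Since $K_X=\pi^*K_M+(n-1)\sum E_j$, and forms of positive degree pulled back from $M$ restrict to zero on each $E_j$,
$$c_1^{BC}(X)\cdot[\Omega_\varepsilon]=c_1^{BC}(M)\cdot[\tilde\omega^{n-1}]-(n-1)\,\varepsilon^{2n-2}\sum_j a_j^{n-1}<0 .$$
Theorem 2(a) now gives $\omega_\varepsilon$. ∎

## 3. Preliminaries

### Linear algebra

For $\Omega=\omega^{n-1}$ put $V(\Omega)=\omega^n$. Write $e_k=i\,dz_k\wedge d\bar z_k$ and $\omega_0=\sum e_k$. At a given point, choose coordinates in which $\omega=\omega_0$. Represent a real $(n-1,n-1)$-form $\beta$ by the Hermitian matrix $H$ defined by
$$H_{kl}\,\omega_0^n=n\,i\,dz_k\wedge d\bar z_l\wedge\beta .$$
Set
$$\operatorname{tr}_\omega\beta=\operatorname{tr}H=n\,\frac{\omega\wedge\beta}{\omega^n},\qquad |\beta|^2_\omega=\operatorname{tr}H^2,\qquad \Delta_\omega u=\operatorname{tr}_\omega(i\partial\bar\partial u\wedge\omega^{n-2}).$$
The matrix of $(\sum\lambda_ke_k)^{n-1}$ is diagonal with entries $\prod_{l\ne k}\lambda_l$, so its determinant is $(\prod\lambda_k)^{n-1}$. Therefore, for small $\beta$,
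$$(n-1)\log\frac{V(\Omega+\beta)}{V(\Omega)}=\log\det(I+H)=\operatorname{tr}_\omega\beta-\tfrac12|\beta|_\omega^2+\sum_{r\ge3}\frac{(-1)^{r-1}}{r}\operatorname{tr}H^r.\tag{2}$$

### Standard analytic tools

We use the strong maximum principle, the method of sub- and supersolutions, and the following facts. Here $0<\alpha<1$, and $B_r$ is the Euclidean ball of radius $r$ about $0$.

**(E1)** A real scalar second-order elliptic operator on $X$ with $C^\alpha$ coefficients is Fredholm of index zero from $C^{2,\alpha}$ to $C^\alpha$.

**(E2)** If $L=a^{kl}\partial_k\partial_l$ is uniformly elliptic on $B_2$ with $C^\alpha$ coefficients, then
$$\|u\|_{C^1(B_1)}\le C\big(\sup|u|+\sup|Lu|\big),\qquad \|u\|_{C^{2,\alpha}(B_1)}\le C\big(\sup|u|+\|Lu\|_{C^\alpha(B_2)}\big).$$
Here $C$ depends only on the dimension, $\alpha$, and the ellipticity and $C^\alpha$ bounds [GT, Theorems 9.11 and 6.2].

**(E3)** A weak solution of $\operatorname{div}(A\nabla w)=\operatorname{div}Y$ on $B_2$ satisfies
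$$\sup_{B_1}|w|\le C\big(\|w\|_{L^2(B_2)}+\sup|Y|\big).$$
Here $C$ depends only on the dimension and on upper and lower bounds for the positive symmetric matrix $A$ [GT, Theorem 8.17].

**(E4)** If $F$ is of class $C^{k,\alpha}$ with $k\ge1$, a $C^{2,\alpha}$ solution of an elliptic equation $F(x,u,Du,D^2u)=0$ is of class $C^{k+2,\alpha}$ [GT, Lemma 17.16].

**(E5)** A continuous self-map of a non-empty compact convex subset of a Banach space has a fixed point [GT, Theorem 11.1].

## 4. Reduction to one step of fixed size

Let $\mathcal P$ be the set of smooth positive forms in $\mathfrak b$. Let $\mathcal P^\alpha$ be the set of positive forms $\Omega+i\partial\bar\partial\varphi$, where $\Omega\in\mathcal P$ and $\varphi$ is a real $(n-2,n-2)$-form of class $C^{2,\alpha}$. We give $\mathcal P^\alpha$ the $C^\alpha$ topology. Its elements are closed in the weak sense, so we may integrate by parts against them. Put $\kappa=2\pi c_1^{BC}(X)\cdot\mathfrak b$.

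We first attach to each form a target volume form.

**Lemma 3.** *Suppose $\kappa\le0$. For each $\Omega'\in\mathcal P^\alpha$ there is a unique $C^2$ volume form $\mu=\mu(\Omega')$ with*
$$\operatorname{Ric}(\mu)\wedge\Omega'=\kappa\mu,\qquad\int_X\mu=1.\tag{3}$$

*(i) The map $\mu:\mathcal P^\alpha\to C^2$ is continuous. If $\Omega'$ is $C^{k,\alpha}$ with $k\ge0$, then $\mu(\Omega')$ is $C^{k+2,\alpha}$.*

*(ii) For each $\Omega=\omega^{n-1}\in\mathcal P$ there is a constant $C_\Omega$ such that, whenever $\Omega'=\Omega+i\partial\bar\partial\varphi$ satisfies $\frac12\Omega\le\Omega'\le2\Omega$,*
$$\sup\Big|\log\frac{\mu(\Omega')}{\mu(\Omega)}\Big|\le C_\Omega\sup|\bar\partial\varphi|_\omega .$$

*Proof.* Take a smooth volume form $\nu$ of mass $1$, and put $Lu=i\partial\bar\partial u\wedge\Omega'/\nu$. The kernel of $L$ consists of the constants, and $\int(Lu)\,\nu=0$ by Stokes' theorem. By (E1), $L$ is an isomorphism between the subspaces of $C^{2,\alpha}$ and $C^\alpha$ of $\nu$-mean zero. So there is a unique $w$ with
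$$Lw=\frac{\operatorname{Ric}(\nu)\wedge\Omega'}{\nu}-\kappa,\qquad\int w\,\nu=0.$$
For $\mu=e^f\nu$, the system (3) becomes
$$L(f-w)=|\kappa|(e^f-1),\qquad\int e^f\nu=1 .$$

If $\kappa=0$, the unique solution is $w$ plus a constant, and it vanishes somewhere. If $\kappa<0$, then $w-\max w$ is a subsolution and $w-\min w$ is a supersolution, so there is a $C^{2,\alpha}$ solution between them. It is unique by the maximum principle, and integrating the equation gives the normalisation. In both cases
$$\sup|f|\le2\sup|w|.\tag{4}$$

(i) The regularity follows from (E4). Along a convergent sequence in $\mathcal P^\alpha$, the operators $L$ converge in norm, so the functions $w$ converge in $C^{2,\alpha}$. By (4) and (E2), the functions $f$ are bounded in $C^{2,\alpha}$. By compactness and uniqueness, they converge in $C^2$ to the solution for the limit form.

(ii) Choose $\nu=\mu(\Omega)$. Then $i\partial\bar\partial w\wedge\Omega'=\operatorname{Ric}(\nu)\wedge i\partial\bar\partial\varphi$. Since $\Omega'$ and $\operatorname{Ric}(\nu)$ are closed, every real $C^1$ function $\zeta$ satisfies
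$$\int i\partial\zeta\wedge\bar\partial w\wedge\Omega'=\int i\partial\zeta\wedge\operatorname{Ric}(\nu)\wedge\bar\partial\varphi .$$
The real part of this identity is an equation $\operatorname{div}(A\nabla w)=\operatorname{div}Y$. Its ellipticity bounds depend only on $\Omega$, and $|Y|\le C_\Omega|\bar\partial\varphi|_\omega$. Taking $\zeta=w$ and using the Poincaré inequality gives $\|w\|_{L^2}\le C_\Omega\sup|Y|$. Now apply (E3) and (4). ∎

For Theorem 2(a), let $\mu(\Omega)$ be given by Lemma 3. For Theorem 2(b), let $\mu(\Omega)$ be the prescribed volume form for every $\Omega$; then (i) and (ii) hold trivially. In both cases define the *defect*
$$D(\Omega)=(n-1)\log\frac{V(\Omega)}{\mu(\Omega)} .$$

**Proposition 4.** *There is $\delta>0$, depending only on $X$, with the following property. For every $\Omega\in\mathcal P$ and every smooth function $g$ with $|g|\le\frac12$, there is $\Omega'\in\mathcal P$ with*
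$$D(\Omega')=D(\Omega)-\delta(1+g).$$

*Proof of Theorem 2, assuming Proposition 4.* Take any $\Omega_0\in\mathcal P$. Choose an integer $J$ so large that $g=D(\Omega_0)/(J\delta)$ satisfies $|g|\le\frac12$. Applying Proposition 4 $J$ times with this $g$ gives $\Omega=\omega^{n-1}\in\mathcal P$ with $D(\Omega)=-J\delta$. Thus $\omega^n=\lambda\mu(\Omega)$ for a constant $\lambda>0$. This proves (b). In case (a), equation (3) gives $s(\omega)=n\kappa/\lambda$. ∎

## 5. Proof of Proposition 4

### Step 1. A Euclidean bump

Let $\chi\ne0$ be a real function in $C_c^\infty(\mathbb C^n)$. Put $P_k=\partial_{z_1}\partial_{\bar z_1}+\partial_{z_k}\partial_{\bar z_k}$ and
$$\theta=\big((P_3\chi)\,e_3-(P_2\chi)\,e_2\big)\wedge e_4\wedge\dots\wedge e_n .$$
This is where we use $n\ge3$. We have
$$\omega_0\wedge i\partial\bar\partial\theta=(P_2P_3\chi-P_3P_2\chi)\,e_1\wedge\dots\wedge e_n=0.$$
On the other hand,
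$$e_2\wedge i\partial\bar\partial\theta=(\partial_{z_1}\partial_{\bar z_1}P_3\chi)\,e_1\wedge\dots\wedge e_n$$
is not identically zero, as the Fourier transform shows. After translating, dilating and multiplying $\theta$ by a constant, we may assume that, for some $\sigma\in(0,1)$,
$$\operatorname{supp}\theta\subset B_1,\qquad\operatorname{tr}_{\omega_0}i\partial\bar\partial\theta=0,\qquad Q:=\tfrac12|i\partial\bar\partial\theta|_{\omega_0}^2\ge1\ \text{ on }B_\sigma.\tag{5}$$
Fix $\theta$ and $\sigma$, depending only on $n$.

### Step 2. Placing the bumps

Let $\Omega=\omega^{n-1}$ and $g$ be given. We use a small parameter $t\in(0,1]$ and a large parameter $N$, and we work with the magnified metric $\eta=N^2\omega$. Distances, gradients and $\Delta$ refer to $\eta$. Lengths are normalised so that $\omega_0$ gives the Euclidean distance.

**Convention on constants.** From now on, $C$ and the constants in $O(\cdot)$ depend only on $n$ and on the largest order $m$ of an isotropy group of $X$ (so $m=1$ for a manifold). They do not depend on $\Omega$, $g$, $t$ or $N$. All statements are made for $N\ge N_0(\Omega,g,t)$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $N\to\infty$ with $\Omega,g,t$ fixed.

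Cover $X$ by the images of compact subsets of finitely many holomorphic uniformising charts. For $y\in X$, choose such a chart $\Phi$ and a lift $\tilde y$ in its compact subset. Choose a complex linear map $A_y$ that pulls $(\Phi^*\omega)(\tilde y)$ back to $\omega_0$, and put
$$\phi_y(z)=\Phi(\tilde y+A_yz/N).$$
Then $\phi_y(0)=y$, and as $N\to\infty$,
$$\phi_y^*\eta\to\omega_0\quad\text{smoothly on every fixed ball, uniformly in }y.\tag{6}$$
Likewise, on fixed balls the local transition maps between the $\phi_y$ differ from rigid motions by $o(1)$ in every $C^k$ norm. For a function or form $u$, define
$$\|u\|=\sup_y\|\phi_y^*u\|_{C^{1/2}(B_1)},$$
where the Hölder norm is the supremum plus the Hölder seminorm. For fixed $N$ this is equivalent to the usual $C^{1/2}$ norm on $X$. Replacing $B_1$ by $B_2$ changes it by a factor of at most $C$.

Among the points at distance at least $m$ from the singular set, choose a maximal family $\{x_j\}$ with mutual distances at least $4$. On a manifold all points are allowed. Write $\phi_j=\phi_{x_j}$ and $R=2m+5$. This family has two properties.

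* *The maps $\phi_j$ embed $B_1$, with pairwise disjoint images.* At an isolated singularity the isotropy group acts unitarily, and freely away from $0$. The eigenvalues of a non-trivial element are non-trivial roots of unity of order at most $m$, so it moves each $z$ by at least $4|z|/m$. Hence distinct lifts of $x_j$ are more than $3$ apart, and $\phi_j$ is injective on $B_1$. Disjointness follows from (6).

* *The sets $\phi_j(B_R)$ cover $X$.* Every point is within $2m$ of an allowed point, hence within $2m+4$ of some $x_j$. Now use (6).

Transplant $\theta$ and $Q$ by $\phi_j$ and extend by zero. Call the results $\theta_j$ and $q_j$, and put $q=\sum q_j$. Then $q\ge0$, $\|q\|\le C$, and $q\ge1$ on each $\phi_j(B_\sigma)$.

### Step 3. A linear equation

Let
$$\mathcal K=\{h\in C^{1/2}(X):\|h-1\|\le1\}.$$
Every $h\in\mathcal K$ satisfies $0\le h\le2$. All the estimates below are uniform in $h\in\mathcal K$.

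**Lemma 5.** *For $h\in\mathcal K$, the equation*
$$qv-t^{-2}\Delta v=h\tag{7}$$
*has a unique solution. It satisfies*
$$0\le v\le C,\qquad|\nabla v|\le Ct,\qquad\sup_y\|\phi_y^*v\|_{C^{2,1/2}(B_1)}\le C.$$

*Proof.* Suppose that $v$ solves (7) with a non-negative right-hand side and has a negative minimum. By the strong maximum principle $v$ is constant, which contradicts (7) where $q>0$. So $v\ge0$. Applying this to $\pm v$ with right-hand side zero gives uniqueness, and (E1) gives existence.

For the upper bound, let $b=\Lambda e^{-\tau|z|^2}$, so that $\Delta_{\omega_0}b=(\tau^2|z|^2-n\tau)b$. Fix $\tau=2n/\sigma^2$, and then fix $\Lambda>0$ so that $\Delta_{\omega_0}b\ge3$ for $\sigma\le|z|\le R$. By (6), in each chart $\phi_j$ we have $\Delta b>2$ on this annulus and $|\Delta b|\le C$ on $B_R$.

The maximum of $v$ is attained at a point $\phi_j(z_0)$ with $|z_0|<R$. Work in this chart. Since $b$ decreases strictly with $|z|$, the function $v+t^2b$ is larger at $z_0$ than anywhere on $\partial B_R$. It therefore attains its maximum over $\overline{B_R}$ at an interior point $z_1$. There
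$$0\ge t^{-2}\Delta v+\Delta b=qv-h+\Delta b\ge qv-2+\Delta b .$$
Since $qv\ge0$, this forces $|z_1|<\sigma$. Hence $q(z_1)\ge1$, and the same inequality gives $v(z_1)\le C$. Thus
$$\max v\le v(z_1)+t^2b(z_1)\le C.$$

Now (7) gives $|t^{-2}\Delta v|\le C$. By (6), we may apply the first estimate of (E2) to $z\mapsto v(\phi_y(z/t))$, which gives $|\nabla v|\le Ct$. Finally $\|\Delta v\|=t^2\|qv-h\|\le C$, and the second estimate of (E2) gives the last bound. ∎

### Step 4. The perturbation

For $h\in\mathcal K$, let $v$ solve (7) and define
$$\psi=t^3\sum_j\sqrt{v(x_j)}\;\theta_j+t^4\,v\,\eta^{n-2},\qquad\Omega_h=\Omega+i\partial\bar\partial\big(N^{2-2n}\psi\big).\tag{8}$$
Write $i\partial\bar\partial\psi=t^3\beta_1+t^4\beta_2$, according to the two terms of $\psi$. Then
$$N^{2n-2}\,\Omega_h=\eta^{n-1}+t^3\beta_1+t^4\beta_2 .\tag{9}$$
By Lemma 5 and the disjointness of the bumps, $\|\beta_1\|+\|\beta_2\|\le C$. We take $t\le1/C$ small enough that $\frac12\Omega\le\Omega_h\le2\Omega$ and that the series in (2) converges in the norm $\|\cdot\|$.

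*The change in $V$.* The following identities hold with errors measured in $\|\cdot\|$:
$$\operatorname{tr}_\eta\beta_1=o(1),\qquad\operatorname{tr}_\eta\beta_2=\Delta v+o(1),\qquad\tfrac12|\beta_1|_\eta^2=\sum_jv(x_j)\,q_j+o(1).$$
The first and third follow from (5), (6) and the disjointness of the bumps. The second holds because every term of $\beta_2-i\partial\bar\partial v\wedge\eta^{n-2}$ contains a derivative of $\eta$, and these tend to zero by (6).

On the support of $q_j$ we have $|v-v(x_j)|+|\nabla v|\le Ct$. Hence
$$\sum_jv(x_j)\,q_j=qv+O(t).$$

Apply (2) to (9), noting that the ratio of volume forms is unchanged by scaling. The quadratic terms involving $\beta_2$ are $O(t^7)$, and the terms of order at least three are $O(t^9)$. Using (7), we obtain
$$(n-1)\log\frac{V(\Omega_h)}{V(\Omega)}=t^4\Delta v-t^6qv+O(t^7)+o(1)=-t^6h+O(t^7)+o(1).\tag{10}$$

*The change in $\mu$.* Let $f=\log\big(\mu(\Omega_h)/\mu(\Omega)\big)$. We claim that
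$$\|f\|=o(1).\tag{11}$$
In case (b), $f=0$. In case (a), the form $\bar\partial\psi$ has degree $2n-3$, so
$$\big|N^{2-2n}\bar\partial\psi\big|_\omega=N^{-1}|\bar\partial\psi|_\eta\le C/N .$$
Lemma 3(ii) gives $\sup|f|=o(1)$.

Write $\Omega_h=\omega_h^{n-1}$. By (3),
$$i\partial\bar\partial f\wedge\Omega_h=\operatorname{Ric}(\mu(\Omega))\wedge\Omega_h-\kappa e^f\mu(\Omega).$$
Thus $\Delta_{\omega_h}f$ is bounded independently of $N$, and so $\sup|\Delta_{N^2\omega_h}f|=o(1)$. By (9), the operator $\Delta_{N^2\omega_h}$ is uniformly elliptic with uniformly bounded $C^{1/2}$ coefficients in the charts $\phi_y$. The first estimate of (E2) now proves (11).

Define $\mathcal R(h)$ by
$$D(\Omega_h)=D(\Omega)-t^6\big(h-\mathcal R(h)\big).\tag{12}$$
Together, (10) and (11) give
$$\|\mathcal R(h)\|\le Ct+o(1).\tag{13}$$

### Step 5. Removing the error

Fix $t$ so small that Step 4 applies and that $Ct\le\frac14$ in (13). Put $\delta=t^6$. **This choice depends only on $n$ and $m$.**

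Since $g$ is smooth and independent of $N$, we have $\|g\|\le\frac12+o(1)$. We can therefore fix $N$, depending on $\Omega$ and $g$, so large that
$$T(h)=1+g+\mathcal R(h)$$
maps $\mathcal K$ into itself.

The set $\mathcal K$ is convex and compact in $C^{1/4}(X)$, and $T$ is continuous in this topology. Indeed, $h\mapsto v$ is a bounded linear map $C^{1/4}\to C^{2,1/4}$, and the square root is continuous on $[0,\infty)$. So $h\mapsto\Omega_h\in\mathcal P^{1/4}$ is continuous. By Lemma 3(i), so is $h\mapsto D(\Omega_h)\in C^{1/4}$.

By (E5), $T$ has a fixed point $h$. For this $h$, (12) becomes
$$D(\Omega_h)=D(\Omega)-\delta(1+g).\tag{14}$$

It remains to show that $\Omega_h$ is smooth. Regard the numbers $v(x_j)$ in (8) as constants and $\mu(\Omega_h)$ as given. Then (14) is a second-order equation for $v\in C^{2,1/2}$ in which all data other than $\mu(\Omega_h)$ are smooth. It is elliptic, because the principal part of its linearisation is a positive multiple of
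$$u\longmapsto\frac{i\partial\bar\partial u\wedge\omega^{n-2}\wedge\omega_h}{\omega_h^n}.$$
Suppose $\Omega_h\in C^{k,1/2}$, as is true for $k=0$. Lemma 3(i) gives $\mu(\Omega_h)\in C^{k+2,1/2}$. Then (E4) gives $v\in C^{k+4,1/2}$, and so $\Omega_h\in C^{k+2,1/2}$. By induction, $v$ and $\Omega_h$ are smooth.

Thus $\Omega'=\Omega_h$ lies in $\mathcal P$ and satisfies (14). This proves Proposition 4, and with it Theorems 2 and 1. ∎

## References

[ACS] D. Angella, S. Calamai, C. Spotti, *On the Chern–Yamabe problem*, Math. Res. Lett. 24 (2017), 645–677.

[AP] C. Arezzo, F. Pacard, *Blowing up and desingularizing constant scalar curvature Kähler manifolds*, Acta Math. 196 (2006), 179–228.

[FG] E. Fusi, F. Giusti, *Blowing up Chern-Ricci flat balanced metrics*, arXiv:2410.22241.

[FWW] J. Fu, Z. Wang, D. Wu, *Form-type Calabi–Yau equations*, Math. Res. Lett. 17 (2010), 887–903.

[Ge] M. George, *Volume forms on balanced manifolds and the Calabi–Yau equation*, arXiv:2406.00995.

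[GS] F. Giusti, C. Spotti, *A Kümmer construction for Chern–Ricci flat balanced manifolds*, Math. Z. 308 (2024), article 61.

[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[Hu] L. Huang, *The form-type Calabi–Yau equation on a class of complex manifolds*, arXiv:2406.12595.

[KW] J. L. Kazdan, F. W. Warner, *Curvature functions for compact 2-manifolds*, Ann. of Math. 99 (1974), 14–47.

[Lo] J. Lohkamp, *Metrics of negative Ricci curvature*, Ann. of Math. 140 (1994), 655–683.

[Mi] M. L. Michelsohn, *On the existence of special metrics in complex geometry*, Acta Math. 149 (1982), 261–295.

[Na] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954), 383–396.

[STW] G. Székelyhidi, V. Tosatti, B. Weinkove, *Gauduchon metrics with prescribed volume form*, Acta Math. 219 (2017), 181–211.

[To] V. Tosatti, *Non-Kähler Calabi–Yau manifolds*, arXiv:1401.4797.

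[TW] V. Tosatti, B. Weinkove, *The Monge–Ampère equation for $(n-1)$-plurisubharmonic functions on a compact Kähler manifold*, J. Amer. Math. Soc. 30 (2017), 311–346.
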